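\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setup}[theorem]{Setup}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bF}{\mathbb{F}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Pic}{Pic}
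\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title{Vojta's theorem on integral points in positive characteristic and Frobenius orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the analogue in characteristic $p$ of Vojta's theorem on integral points of semiabelian varieties, with no restriction on the isotrivial part. Let $U$ be the complement of a divisor in a closed subvariety of a semiabelian variety. If $U$ has a Zariski dense set of integral points over a finitely generated ring, then $U$ is a translate of the preimage, under a homomorphism, of a variety defined over a finite field. We describe all sets of integral points of $U$ in terms of subgroups and sums of Frobenius orbits. Over global function fields, it follows that the complement of an ample divisor in an abelian variety has potentially dense integral points exactly when it is isogenous to a product of punctured constant elliptic curves.

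The main step shows that integrality forces the pullback of the divisor under an iterated Verschiebung to descend to the subfield of $p^n$-th powers.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Main results}
This paper determines the sets of integral points on complements of divisors in semiabelian varieties, and in their subvarieties, in characteristic $p>0$. Fix an algebraically closed field $\Omega$ of characteristic $p$, and let $\bF\subset\Omega$ be the algebraic closure of $\bF_p$. A variety over $\Omega$ is \textbf{constant} if it is given with a model over $\bF$. An abelian variety is \textbf{isotrivial} if it is isogenous to a constant one.

Frobenius endomorphisms of constant varieties preserve integrality, so they produce infinite families of integral points that have no counterpart over number fields. An \textbf{orbit sum} in a semiabelian variety $G/\Omega$ is a set
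\begin{equation}\label{eq:orbit}
\{\,c+\psi(F^{n_1}\gamma_1+\dots+F^{n_r}\gamma_r)\ :\ n_1,\dots,n_r\geq 0\,\}.
\end{equation}
Here $G_0$ is a semiabelian variety defined over a finite field $\bF_q$, $F$ is its $q$-power Frobenius, $\psi:G_0\to G$ is a homomorphism over $\Omega$, $c\in G(\Omega)$, and $\gamma_j\in G_0(\Omega)$. When $r=0$ this is a single point. For abelian varieties our result reads as follows.

\begin{theorem}\label{thm:abelian}
Let $K$ be a global function field with algebraic closure $\Omega$. Let $A/K$ be an abelian variety of dimension $g$, let $D$ be an effective ample divisor, and put $U=A\setminus D$. Let $\rho$ be the number of isotrivial simple isogeny factors of $A_\Omega$, counted with multiplicity.
\begin{enumerate}
\item For every finite set $S$ of places, every set of $S$-integral points of $U$ is contained in finitely many orbit sums with $r\leq\rho$. It has $O((\log t)^\rho)$ points of logarithmic height at most $t$.
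\item The variety $U$ has a Zariski dense set of $S$-integral points, for some finite extension of $K$ and some $S$, if and only if the following holds. There are constant elliptic curves $E_j$, finite sets $T_j\subset E_j(\bF)$, an isogeny $\sigma:E_1\times\dots\times E_g\to A_\Omega$ and a point $c\in A(\Omega)$ such that
\[
\sigma^{-1}(U-c)=(E_1\setminus T_1)\times\dots\times(E_g\setminus T_g).
\]
\end{enumerate}
\end{theorem}

We deduce this from two theorems that hold for all semiabelian varieties and all finitely generated rings. A set $\Sigma$ of points of a variety $W/\Omega$ is \textbf{integral in $W$} if $\Sigma\subset\cW(R)$ for some finitely generated ring $R\subset\Omega$ and some separated model $\cW$ of $W$ of finite type over $R$. When $\Omega$ is the algebraic closure of a global field, these are the sets of $S$-integral points over its finite extensions.

We call a locally closed subvariety $U\subset G$ \textbf{relatively affine} if the inclusion $U\to G$ is an affine morphism. The main example is $U=X\setminus D$, where $X\subset G$ is closed and $D$ is an effective Cartier divisor on $X$. Every affine locally closed subvariety is also relatively affine.

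\begin{theorem}\label{thm:geometric}
Let $G/\Omega$ be a semiabelian variety and let $U\subset G$ be irreducible and relatively affine. Suppose that $U$ has a Zariski dense integral subset. Then
\[
U=c+h^{-1}(U_0),
\]
where $c\in G$, $h:G'\to G_0$ is a surjective homomorphism from a semiabelian subvariety $G'\subset G$ to a constant semiabelian variety, and $U_0\subset G_0$ is a constant locally closed subvariety.
\end{theorem}

The second theorem describes the points themselves. A \textbf{hull} of the orbit sum \eqref{eq:orbit} is a set $c+\psi(Z_1+\dots+Z_r)$, where each $Z_j\subset G_0$ is a locally closed subvariety that is defined over $\bF_q$ and contains $\gamma_j$. A \textbf{Frobenius set} in $G$ is the preimage of an orbit sum in $G/H$, for some algebraic subgroup $H\subset G$. Its hulls are the preimages of the hulls of that orbit sum.

\begin{theorem}\label{thm:structure}
Let $G/\Omega$ be a semiabelian variety and let $U\subset G$ be relatively affine. A subset $\Sigma\subset U$ is integral in $U$ if and only if it lies in a finitely generated subgroup of $G(\Omega)$ and is covered by finitely many Frobenius sets, each having a hull contained in $U$.
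\end{theorem}

\begin{remark}
Some hypothesis on the boundary is needed. Let $t\in\Omega\setminus\bF$ and $U=\bG_m^2\setminus\{(1,1),(t,t)\}$. The points $(t^{p^m},t^{1+p^n})$ are Zariski dense, and they are integral over $\bF_p[t,1/t(t-1)]$. But no translate of $U$ is constant, so by Lemma~\ref{lem:constant} the conclusion of Theorem~\ref{thm:geometric} fails.
\end{remark}

\begin{remark}
We assume nothing about $p$, the Newton polygon of $G$, its Kodaira--Spencer map, or the singularities of $U$. The results are qualitative: we do not bound the number of Frobenius sets needed for a given ring and model.
\end{remark}

\subsubsection{Lang's conjecture}
Lang \cite{La60} conjectured that an affine open subset of an abelian variety has finitely many integral points. Faltings \cite{Fa91} proved this over number fields. For function fields of characteristic zero, see Parshin \cite{Pa90} and Buium--Voloch \cite{BV93}. Vojta \cite{Vj96}, \cite[Theorem 0.4]{Vj99} extended Faltings' theorem to the complement of a divisor in a closed subvariety of a semiabelian variety: over a number field, its integral points lie on finitely many translates of subgroups contained in it. Theorems~\ref{thm:geometric} and \ref{thm:structure} are the form that this statement takes in characteristic $p$.

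In characteristic $p$ the case of \emph{closed} $U$ is the Mordell--Lang problem. There Theorem~\ref{thm:geometric} was conjectured and partly proved by Abramovich--Voloch \cite{AV92}, and proved by Hrushovski \cite{Hr96}. The description by Frobenius orbits is due to Moosa--Scanlon \cite{MS04} for constant $G$ and to Ghioca--Yang \cite{GY} in general. Our Frobenius sets are a variant of the pseudo-generalized $F$-sets of \cite{GY}. For counting results in the closed case, see \cite{BGM}. We use the theorems of Hrushovski and Moosa--Scanlon as inputs.

Less was known once a divisor is removed. Voloch treated elliptic curves \cite{Vo90}, and proved finiteness for affine open subsets of ``sufficiently general'' abelian varieties over global function fields \cite{Vo95}. The latter work proceeds by Diophantine approximation; see also \cite[\S 6]{Hr96}. In the presence of isotrivial factors the analogue of Faltings' approximation theorem is false, because Frobenius multiplies local and global heights by the same factor. We know of no earlier description of the integral points off a divisor even for a constant simple abelian surface.

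\subsubsection{Application to finiteness}
Theorem~\ref{thm:structure} gives a geometric criterion for finiteness.

\begin{corollary}\label{cor:finite}
Suppose that $\Omega\neq\bF$, and let $U\subset G$ be relatively affine. Every integral subset of $U$ is finite if and only if $U$ contains no translate of a positive-dimensional algebraic subgroup and every morphism from a constant curve to $U$ has finite image.
\end{corollary}

The curves in this statement need not be complete.

\subsection{Method of proof}
The proof uses no height estimates. It has four steps:
\begin{enumerate}
\item a reduction to a torsor under a semiabelian variety over a smooth constant base;
\item a descent of the boundary divisor along the Verschiebung;
\item an isotriviality theorem, which also shows that the integral points are highly divisible by Frobenius;
\item an induction on dimension, which turns this divisibility into Frobenius sets.
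\end{enumerate}

\subsubsection{Descent along the Verschiebung}
We sketch the second step for a divisor $D$ on an abelian variety $A$ over a finitely generated field $K$. Let $Q$ be a power of $p$. The Frobenius twist $A^{(Q)}$ is defined over $K^Q$. The points in one coset $b+2QA(K)$ lift to $K^Q$-points under the map $\pi=b+2V:A^{(Q)}\to A$, where $V$ is the Verschiebung. The line bundle $\pi^*\cO(D)$ always descends to $K^Q$.

At an integral point, the equation of $\pi^*D$ takes a unit value, and there are finitely many units modulo $Q$-th powers. If the integral points are dense, it follows that the divisor $\pi^*D$ itself descends to $K^Q$. Since this is a statement about schemes, the stabilizer scheme of $\pi^*D$ descends too. When $D$ has trivial stabilizer scheme, the quotient of $A^{(Q)}$ by this group is $A$. So $A$ descends to $K^Q$ for every $Q$.

\subsubsection{The general case}
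For a semiabelian variety we decompose the equation of $D$ into eigensections of the maximal torus. Their divisors control the abelian coordinates of the integral points, and their ratios control the toric coordinates. The closure of a set of integral points may be singular, and the class of a divisor on it need not come from $G$. The first step removes both difficulties.

The strategy of proving isotriviality by descending a Verschiebung pullback to every $K^Q$ comes from \cite{AV92}, and descent by Frobenius and Verschiebung was applied to integral points on elliptic curves in \cite{Vo90}. The decomposition into eigensections and Lemma~\ref{lem:nondeg} have counterparts in \cite[\S 2]{Vj99}. The induction in the fourth step follows the pattern of \cite{MS04}.

\subsection*{Organization of the paper}
Section~\ref{sec:prelim} collects facts on constant varieties and integral sets, and recalls the Mordell--Lang theorems. Section~\ref{sec:reduction} derives all the results above from Theorem~\ref{thm:tech}, a statement about sequences. Section~\ref{sec:torsor} constructs the torsor, Section~\ref{sec:descent} carries out the descent, and Section~\ref{sec:iso} proves the isotriviality theorem. Section~\ref{sec:final} completes the proof of Theorem~\ref{thm:tech}.

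\section{Preliminaries}\label{sec:prelim}

Varieties are reduced and quasi-projective over $\Omega$, and are identified with their sets of $\Omega$-points. Algebraic subgroups and stabilizers are reduced, unless we say \emph{subgroup scheme} or \emph{stabilizer scheme}. The stabilizer scheme of a closed subscheme is a closed subgroup scheme, and its formation commutes with extension of the ground field \cite[II, \S1, 3.6]{DG70}. Translation by $a$ is written $t_a$.

If $U\to X$ is an affine open immersion with dense image, then $X\setminus U$ is empty or of pure codimension one \cite[IV, 21.12.7]{EGA}. We refer to this as \emph{purity}.

\subsection{Constant varieties}
A subvariety, divisor or line bundle on a constant variety is called constant if it is defined over $\bF$. If $K\subset\Omega$ is a finitely generated field, then $\bigcap_nK^{p^n}=K\cap\bF$ is finite. A closed subscheme of a constant variety has a smallest field of definition \cite[IV, 4.8.11]{EGA}. So if it is defined over $K^{p^n}$ for every $n$, it is constant.

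\begin{lemma}\label{lem:constant}
Let $G_0$ be a constant semiabelian variety.
\begin{enumerate}
\item Every algebraic subgroup of $G_0$ is constant. Every homomorphism from $G_0$ to a constant semiabelian variety is defined over $\bF$.
\item If $\psi:G_0\to G'$ is a surjective homomorphism, then there is a bijective isogeny from $G'$ to a constant semiabelian variety.
\end{enumerate}
\end{lemma}
\begin{proof}
The torsion points of an algebraic subgroup are dense in it, and they lie in $G_0(\bF)$. Applying this also to graphs gives (1). For (2), let $N$ be the reduced kernel of $\psi$. Then $G_0/N$ is constant and $G_0/N\to G'$ has infinitesimal kernel. Hence a power of the Frobenius endomorphism of $G_0/N$ factors through $G'$.
\end{proof}

\begin{lemma}\label{lem:isogeny}
Let $h:G\to G_1$ be an isogeny and let $\Phi\subset G_1$ be an orbit sum with hull $\Xi$. Then $h^{-1}(\Phi)$ is a finite union of orbit sums having hulls in $h^{-1}(\Xi)$. The same holds for Frobenius sets.
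\end{lemma}
\begin{proof}
Write $\Phi$ as in \eqref{eq:orbit}. Choose an isogeny $h':G_1\to G$ with $hh'=[m]$, and choose $\gamma_j'$ with $m\gamma'_j=\gamma_j$. Use the homomorphism $h'\psi$, the points $\gamma'_j$, the subvarieties $[m]^{-1}Z_j$, and each of the preimages of $c$. For a Frobenius set with subgroup $H$, apply this to the isogeny $G/h^{-1}(H)\to G_1/H$.
\end{proof}

\subsection{Integral sets}
Spreading out shows that integrality is preserved by finite unions, products and images under morphisms. A subset of a closed subvariety is integral in it if and only if it is integral in the ambient variety.

Let $\varphi:W\to X$ be a morphism and let $U\subset X$ be locally closed. Then $\varphi^{-1}(U)$ is closed in $W\times U$. So a set that is integral in $W$, and whose image is an integral subset of $U$, is integral in $\varphi^{-1}(U)$.

We use three finiteness theorems \cite[Chapter 2, \S7 and Chapter 6]{La83}. For a normal finitely generated domain $R$, the unit group and the divisor class group are finitely generated. So is the group of points of an abelian variety over the fraction field of $R$. In particular, every finitely generated domain has a localization $R[1/f]$ that is a unique factorization domain.

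\begin{lemma}\label{lem:integral}
\begin{enumerate}
\item A subset of a semiabelian variety $G$ is integral in $G$ if and only if it lies in a finitely generated subgroup.
\item If $W$ is defined over a finitely generated field $K$ and $\Sigma\subset W(K)$ is integral, then $\Sigma\subset\cW(R)$ for a model $\cW$ over a finitely generated ring $R$ with fraction field $K$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) follows from the finiteness theorems, applied to a model that is an extension of an abelian scheme by a split torus.

For (2), take a separated model $\cW$ over some such $R$, and a finitely generated ring $R_1\supset R$ with $\Sigma\subset\cW(R_1)$. After inverting an element of $R$, the ring $R_1$ is faithfully flat over $R$. The two pullbacks of a point of $\Sigma$ to $R_1\otimes_RR_1$ agree after tensoring with $K$. By flatness and separatedness they agree, so the point descends to $R$.
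\end{proof}

\subsection{Generic and $F$-divisible sequences}
A sequence in an irreducible variety is \textbf{generic} if each proper closed subset contains only finitely many of its terms. Every sequence in a variety has a subsequence that is generic in some irreducible closed subvariety.

The Zariski closure of a set of $K$-points is defined over $K$, and a finitely generated field is countable. Hence every dense integral subset of an irreducible variety contains a generic sequence. We call a sequence integral if its set of terms is integral.

\begin{definition}
A sequence $(x_i)$ in a constant variety $W$ is \textbf{$F$-divisible} if there is a finitely generated field $K$, containing a finite field of definition of $W$, such that all $x_i$ lie in $W(K)$ and, for each $n$, we have $x_i\in W(K^{p^n})$ for all large $i$.
\end{definition}

Morphisms defined over $\bF$ preserve $F$-divisibility.

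\begin{lemma}\label{lem:div}
Let $(x_i)$ be a sequence in a constant variety $W$.
\begin{enumerate}
\item If $(x_i)$ is $F$-divisible, then the defining condition holds for every finitely generated field over which $W$ and all the $x_i$ are defined.
\item If $(x_i)$ is $F$-divisible and generic in a closed subvariety $Z$, then $Z$ is constant.
\item Let $f:W\to W_1$ be a finite morphism defined over $\bF$. If the $x_i$ are defined over one finitely generated field and $(f(x_i))$ is $F$-divisible, then $(x_i)$ is $F$-divisible.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The condition passes to larger fields. Conversely, let $K\subset K_1$ be finitely generated fields. There are finite purely inseparable extensions $K^+/K$ and $K_1^+/K_1$ such that $K_1^+$ is a separable extension of $K^+$. If $(K^+)^{p^e}\subset K$, then
\[
K\cap K_1^{p^{n+e}}\subset K^+\cap (K_1^+)^{p^{n+e}}=(K^+)^{p^{n+e}}\subset K^{p^n}.
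\]

(2) For each $n$, the variety $Z$ is the closure of a set of $K^{p^n}$-points, so it is defined over $K^{p^n}$.

(3) Let $p^e$ bound the lengths of the fibers of $f$. Suppose that $x_i\in W(K)$ and $f(x_i)\in W_1(K^{p^{n+e}})$. The field generated by $x_i$ over $K^{p^{n+e}}$ is purely inseparable of degree at most $p^e$. So it is contained in $K^{p^n}$.
\end{proof}

\subsection{The Mordell--Lang theorems}

\begin{theorem}\label{thm:ML}
Let $G/\Omega$ be a semiabelian variety, $X\subset G$ a closed subvariety, and $\Gamma\subset G(\Omega)$ a finitely generated subgroup.
\begin{enumerate}
\item \textup{(Hrushovski \cite[Theorem 1.1]{Hr96})} Suppose that $X$ is irreducible and $X\cap\Gamma$ is dense in $X$. Then $X=c+h^{-1}(X_0)$, where $c\in G$, $h$ is a surjective homomorphism from a semiabelian subvariety of $G$ to a constant semiabelian variety, and $X_0$ is a constant closed subvariety.
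\item \textup{(Moosa--Scanlon \cite[Theorem B]{MS04})} Suppose that $G$ is defined over $\bF_q$ and that $\Gamma$ is stable under its Frobenius $F$. Then $X\cap\Gamma$ is a finite union of sets
\[
\{a+F^{kn_1}\gamma_1+\dots+F^{kn_r}\gamma_r: n_j\geq0\}+\Delta,
\]
where $k\geq1$, $a,\gamma_j\in G$, and $\Delta$ is a subgroup of $\Gamma$.
\end{enumerate}
\end{theorem}

These formulations are the ones recalled in \cite[\S1]{GY}.

\begin{corollary}\label{cor:ML}
Let $(P_i)$ be an integral sequence in $G$ that is generic in an irreducible closed subvariety $X$. Let $H$ be the identity component of the stabilizer of $X$. Then the image in $G/H$ of some subsequence lies in an orbit sum.
\end{corollary}
\begin{proof}
Dividing by $H$, we may assume that $X$ has finite stabilizer. In Theorem~\ref{thm:ML}(1), the map $h$ is then an isogeny and $X_0$ has finite stabilizer. Since $F$ is integral over $\bZ$, the points $h(P_i-c)$ lie in an $F$-stable finitely generated group.

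By Theorem~\ref{thm:ML}(2), a subsequence of them lies in a set $\Phi+\Delta\subset X_0$, with $\Phi$ an orbit sum and $\Delta$ a group. This set is dense in $X_0$. So $\Delta$ stabilizes $X_0$ and is finite. Now apply Lemma~\ref{lem:isogeny}.
\end{proof}

\section{Reduction to a theorem on sequences}\label{sec:reduction}

All the results of the introduction follow from the next theorem.

\begin{theorem}\label{thm:tech}
Let $U\subset G$ be irreducible and relatively affine, with trivial stabilizer. Let $(P_i)$ be a generic integral sequence in $U$. Then there are a point $c\in G$, a semiabelian subvariety $G'$ with $U\subset c+G'$, and a bijective isogeny $h:G'\to G_0$ to a constant semiabelian variety, such that
\begin{enumerate}
\item the subvariety $h(U-c)$ is constant;
\item a subsequence of $(h(P_i-c))$ is $F$-divisible.
\end{enumerate}
\end{theorem}

We assume Theorem~\ref{thm:tech} throughout this section. Its proof occupies Sections~\ref{sec:torsor}--\ref{sec:final}.

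\subsection{Semiabelian varieties}

\begin{proof}[Proof of Theorem~\ref{thm:geometric} assuming Theorem~\ref{thm:tech}]
The stabilizer $N$ of $U$ is an algebraic subgroup, being the intersection of the stabilizers of $\ol U$ and $\ol U\setminus U$. The image $U/N\subset G/N$ is relatively affine by faithfully flat descent. It has trivial stabilizer and a dense integral subset.

Apply Theorem~\ref{thm:tech}(1) to $U/N$, and let $G'\subset G$ be the preimage of the resulting semiabelian subvariety. This gives the required description of $U$, provided that $G'$ is connected. Since $U$ is irreducible and $N$-stable, the group $N$ lies in the identity component of $G'$. As $G'/N$ is connected, so is $G'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:structure} assuming Theorem~\ref{thm:tech}]
Call a Frobenius set \emph{adapted} if it has a hull contained in $U$.

Suppose first that $\Sigma$ lies in a finitely generated group and in one adapted Frobenius set. With the notation of the definition, put
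\[
W=\{(P,z_1,\dots,z_r)\in G\times Z_1\times\dots\times Z_r:\ P\bmod H=c+\psi(z_1+\dots+z_r)\}.
\]
Each $P\in\Sigma$ lifts to a point $(P,F^{n_1}\gamma_1,\dots,F^{n_r}\gamma_r)$ of $W$. The orbit of $\gamma_j$ is integral in $Z_j$, and $W$ is closed in the product. So the lifts form an integral subset of $W$. The first projection maps $W$ to $U$, and hence $\Sigma$ is integral in $U$.

Conversely, let $\Sigma$ be integral in $U$. It lies in a finitely generated group by Lemma~\ref{lem:integral}. We construct the covering by induction on $\dim U$, the case of dimension zero being clear.

Intersecting $U$ with the components of the closure of $\Sigma$, we may assume that $U$ is irreducible and $\Sigma$ is dense. Dividing by the stabilizer of $U$, we may assume that it is trivial. By Theorem~\ref{thm:tech}(1) and Lemma~\ref{lem:isogeny}, we may then replace $U$ by $h(U-c)$. This is again relatively affine, by Chevalley's theorem \cite[II, 6.7.1]{EGA}. So $G$ and $U$ are defined over a finite field $\bF_q$, with Frobenius $F$. We may also assume that $\Sigma=U(R)$, where $R\subset\Omega$ is a normal finitely generated $\bF_q$-algebra with fraction field $K$. Normality gives
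\[
U(R)\cap U(K^q)=U(R^q)=F(U(R)).
\]

We claim that $\Sigma_0=U(R)\setminus F(U(R))$ is not dense in $U$. Otherwise, apply Theorem~\ref{thm:tech} to a generic sequence $(P_i)$ in $\Sigma_0$, obtaining new data $c,G',h$. By Lemma~\ref{lem:constant}, $G'$ and $h$ are defined over $\bF$. So $U-c$ is constant, and by Lemma~\ref{lem:div}(3) a subsequence of $(P_i-c)$ is $F$-divisible. Since $U$ is constant and has trivial stabilizer, $c$ is fixed by $\operatorname{Aut}(\Omega/\bF)$. Thus $c\in G(\bF)$, and a subsequence of $(P_i)$ is $F$-divisible. By Lemma~\ref{lem:div}(1), some $P_i$ lies in $U(K^q)$. This contradicts $P_i\in\Sigma_0$ and proves the claim.

By induction, $\Sigma_0$ is covered by finitely many adapted Frobenius sets. Every point of $U(R)$ outside the finite set $U(K\cap\bF)$ lies in $F^m\Sigma_0$ for some $m\geq0$. It therefore remains to cover $\bigcup_mF^m\Phi$, for an adapted Frobenius set $\Phi$, by finitely many adapted Frobenius sets.

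Let $\Phi$ be given by $H$, $c$, $\psi:G_0\to G/H$ and $\gamma_j\in Z_j$. By Lemma~\ref{lem:constant}, there is an $e$ such that $H$ and $\psi$ are defined over $\bF_{q^e}$. We choose $e$ so that this field contains the given field of definition of $G_0$ and the $Z_j$. Splitting the exponents into residue classes, we may assume that the Frobenius used to define $\Phi$ is the $q^e$-power one.

Then $\bigcup_mF^{em}\Phi$ lies in the Frobenius set $\Phi^+$ defined by the homomorphism
\[
G_0\times G/H\to G/H,\qquad (x,z)\mapsto\psi(x)+z,
\]
the points $(\gamma_1,0),\dots,(\gamma_r,0),(0,c)$, and the translation $0$. Consider the set of $z\in G/H$ such that $U$ contains the preimage of $z+\psi(Z_1+\dots+Z_r)$. It is constructible, defined over $\bF_{q^e}$, and contains $c$. Hence it contains a locally closed subvariety defined over $\bF_{q^e}$ that passes through $c$. So $\Phi^+$ is adapted.

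Finally, $F$ is a bijective isogeny preserving $U$, so it takes adapted Frobenius sets to adapted Frobenius sets. The sets $F^a\Phi^+$ with $0\leq a<e$ give the required covering.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:finite}]
An infinite integral subset gives an infinite Frobenius set with a hull in $U$. Then $\dim H>0$, or some $\psi(Z_j)$ is infinite. In the first case $U$ contains a translate of $H$. In the second, $Z_j$ contains a constant curve with infinite image under $\psi$, and a translate of this image lies in $U$.

Conversely, a positive-dimensional semiabelian variety over $\Omega\neq\bF$ has a point of infinite order (see \cite{FJ74} for abelian varieties), so its translates have infinite integral subsets. On a constant curve, the Frobenius orbit of a point not defined over $\bF$ is infinite and integral.
\end{proof}

\subsection{Abelian varieties}

\begin{proof}[Proof of Theorem~\ref{thm:abelian}]
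Since $U$ is affine, a Frobenius set with a hull in $U$ has finite $H$. By Theorem~\ref{thm:structure} and Lemma~\ref{lem:isogeny}, every integral set is covered by finitely many orbit sums \eqref{eq:orbit} with hulls
\[
c+\psi(Z_1+\dots+Z_r)\subset U.
\]
Replace $F$ by a power, split the exponents into residue classes, and shrink the $Z_j$. We may then assume that each $Z_j$ is irreducible and that $\gamma_j$ is a generic point of it over $\bF$. Absorb into $c$ the terms for which $\psi(Z_j)$ is a point. The remaining $Z_j$ are curves, since $\Omega$ has transcendence degree one. Let $A_j\subset A$ be the abelian subvariety generated by $\psi(Z_j)-\psi(Z_j)$. It is nonzero, and it is isotrivial by Lemma~\ref{lem:constant}.

Let $C_j$ be the smooth projective model of $Z_j$, and let $f_j:C_j\to A$ extend $\psi$. Take $j\neq l$ and fix a point in each of the other curves $Z_k$. We obtain a map $c'+f_j+f_l:C_j\times C_l\to A$ under which $D$ pulls back to a divisor supported on fibers of the two projections. Writing $\phi_D$ for the polarization, we conclude that the composite
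\[
\Jac(C_j)\longrightarrow A\xrightarrow{\ \phi_D\ }A^\vee\longrightarrow\Jac(C_l)^\vee
\]
is zero. So the $A_j$ are pairwise orthogonal for $\phi_D$. The pullback of $\phi_D$ under the sum map $\sigma:\prod A_j\to A$ is therefore a product of polarizations. Hence $\sigma$ has finite kernel, and $r\leq\rho$.

Let $\hat h$ be the N\'eron--Tate height attached to $D+[-1]^*D$. The map $\psi$ factors through the maximal abelian quotient of $G_0$. The pullback of this divisor class to that quotient is symmetric, hence constant, and we may assume that it is defined over $\bF_q$. Each $\psi(Z_j)$ lies in a translate of $A_j$ by a torsion point. By orthogonality,
\[
\hat h\big(\psi(F^{n_1}\gamma_1+\dots+F^{n_r}\gamma_r)\big)=\sum_jq^{n_j}\,\hat h(\psi(\gamma_j)).
\]
If $\psi(\gamma_j)$ were killed by $m\geq1$, then $Z_j$ would lie in the constant subgroup $\ker(m\psi)$, and $\psi(Z_j)$ would be a point. So every $\hat h(\psi(\gamma_j))$ is positive. This proves (1).

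If the integral set is dense, then so is one of the hulls, and for this one $r\geq g$. Since $\sigma$ has finite kernel, we get $r=g$, the $A_j$ are elliptic curves, and $\sigma$ is an isogeny. An isotrivial elliptic curve has $j$-invariant in $\bF$, so each $E_j=A_j$ is constant.

By Lemma~\ref{lem:constant}(1), $\psi(Z_j)$ is a translate of a constant dense open subset of $E_j$. After changing $c$, the set $\sigma^{-1}(U-c)$ therefore contains a product of constant dense open subsets. Its complement is a divisor, so it has the form stated in (2). Conversely, a product of infinite Frobenius orbits is dense and integral in $\prod(E_j\setminus T_j)$, and its image under $c+\sigma$ is dense and integral in $U$.
\end{proof}

\section{Torsors over a constant base}\label{sec:torsor}

In this section we replace $U$ by a smooth variety of the following kind.

\begin{setup}\label{setup}
Let $Y$ be a constant dense open subset of a constant smooth irreducible projective variety $\ol Y$. Let $\beta:Y\to G_0$ be a morphism defined over $\bF$ to a constant semiabelian variety. Let
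\[
0\longrightarrow T\longrightarrow E\longrightarrow A\times G_0\longrightarrow0
\]
be an exact sequence of semiabelian varieties, with $T$ a torus and $A$ an abelian variety. Put
\[
H=\ker(E\to G_0),\qquad X=E\times_{G_0}Y,\qquad Z=A\times Y.
\]
Thus $X\to Y$ is an $H$-torsor and $\pr:X\to Z$ is a $T$-torsor. We are also given:
\begin{enumerate}
\item an effective divisor $D$ on $X$ whose stabilizer scheme in $H$ is trivial;
\item a generic integral sequence $x_i=(e_i,y_i)$ in $X\setminus D$ such that $(y_i)$ is $F$-divisible.
\end{enumerate}
We write $a_i\in A$ for the image of $e_i$.
\end{setup}

\begin{proposition}\label{prop:torsor}
Let $U\subset G$ and $(P_i)$ be as in Theorem~\ref{thm:tech}. After translating $U$, dividing $G$ by an infinitesimal subgroup scheme and passing to a subsequence, there are data as in Setup~\ref{setup} and a morphism $\varphi:X\to G$ such that $\varphi(x_i)=P_i$ and $\varphi^{-1}(U)=X\setminus D$.
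\end{proposition}

\subsection{Parametrizing an orbit sum}

\begin{lemma}\label{lem:param}
Let $(P_i)$ be a sequence in an orbit sum defined by $\psi:G_0\to G$. After passing to a subsequence, we can write $P_i=c+\psi\beta(y_i)$, with $c\in G$ and with $\beta:Y\to G_0$ as in Setup~\ref{setup}, in such a way that
\begin{enumerate}
\item the sequence $(y_i)$ is integral, generic and $F$-divisible in $Y$;
\item $Y$ is closed in a torus $\bT$ and contains no translate of a nontrivial subtorus.
\end{enumerate}
\end{lemma}
\begin{proof}
Write a subsequence as $P_i=c+\psi(\sum_{j=1}^rF^{n_{ij}}\gamma_j)$, with $r$ as small as possible. If $r=0$, take $Y$ to be a point. Otherwise, minimality shows that no $\gamma_j$ lies in $G_0(\bF)$. It also shows that no exponent $n_{ij}$, and no difference $n_{ij}-n_{il}$ with $j\neq l$, is bounded along a subsequence, since we could then absorb a term into $c$ or merge two terms. After reordering and passing to a subsequence,
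\begin{equation}\label{eq:gaps}
n_{i1}\to\infty\qquad\text{and}\qquad n_{i,j+1}-n_{ij}\to\infty\quad(1\leq j<r).
\end{equation}

By de Jong's theorem \cite[Theorem 4.1]{dJ96}, some finite extension of $\bF(\gamma_1,\dots,\gamma_r)$ in $\Omega$ is the function field of a smooth projective variety $\ol B$ over $\bF$. Let $\eta\in\ol B(\Omega)$ be the corresponding point. Choose a dense affine open $B\subset\ol B$ on which each $\gamma_j$ defines a morphism $\beta_j:B\to G_0$, with $\beta_j(\eta)=\gamma_j$.

Take generators $u_l\notin\bF$ of the coordinate ring of $B$, and shrink $B$ by inverting all $u_l(1-u_l)$. Then $B$ is closed in a power of $\bP^1\setminus\{0,1,\infty\}\subset\bG_m^2$. So $Y=B^r$ satisfies (2). After fixing the $n_{ij}$ modulo an integer, and modifying $F$ and the $\gamma_j$ accordingly, we may assume that $B$ and the $\beta_j$ are defined over $\bF_q$. Put
\[
\beta(b_1,\dots,b_r)=\sum_j\beta_j(b_j),\qquad y_i=(F^{n_{i1}}\eta,\dots,F^{n_{ir}}\eta).
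\]
Then $P_i=c+\psi\beta(y_i)$, and $(y_i)$ is integral and $F$-divisible.

We show by induction on $r$ that \eqref{eq:gaps} makes $(y_i)$ generic. Suppose that a subsequence is generic in a closed subvariety $Y_1\subset B^r$. By Lemma~\ref{lem:div}(2), $Y_1$ is constant. So along a further subsequence, the constant closed set $Y_2=F^{-n_{i1}}(Y_1)$ is independent of $i$. It contains the points
\[
(\eta,F^{n_{i2}-n_{i1}}\eta,\dots,F^{n_{ir}-n_{i1}}\eta),
\]
and so by induction it contains $\{\eta\}\times B^{r-1}$. As $\eta$ is generic over $\bF$, we get $Y_2=B^r$. Hence $Y_1=B^r$.
\end{proof}

\subsection{Construction of the torsor}

\begin{proof}[Proof of Proposition~\ref{prop:torsor}]
Choose a semiabelian subvariety $H\subset G$ of smallest dimension such that the image in $G/H$ of a subsequence of $(P_i)$ lies in an orbit sum. There is one, because $H=G$ has this property. Let $\psi:G_0\to G/H$ be the homomorphism defining the orbit sum. Let $T$ be the maximal torus of $H$, and put $A=H/T$.

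The kernel of $G/T\to G/H$ is the abelian variety $A$. By Poincar\'e reducibility, applied in the maximal abelian quotient of $G/T$, some homomorphism $G/T\to A$ restricts to an isogeny on $A$. Hence some multiplication $[m]$ on $G/H$, with $m\geq1$, lifts to a homomorphism $G/H\to G/T$. Replace $\psi$ by $m\psi$, and replace the $\gamma_j$ by $m$-th division points. We may thus assume that $\psi$ lifts to $\wt\psi:G_0\to G/T$.

Apply Lemma~\ref{lem:param} in $G/H$, and translate $U$ so that $c=0$. Put $E=G\times_{G/H}G_0$. The lift $\wt\psi$ identifies $E/T$ with $A\times G_0$. We have
\[
X=E\times_{G_0}Y=G\times_{G/H}Y\subset G\times\bT .
\]
Let $x_i=(P_i,y_i)\in X$, and let $\varphi:X\to G$ be the projection.

\emph{The sequence $(x_i)$ is generic in $X$.} Suppose that a subsequence is generic in an irreducible closed subvariety $X_1\subset X$. Let $H_1$ be the identity component of the stabilizer of $X_1$ in $G\times\bT$. By Lemma~\ref{lem:param}(2), $H_1$ has trivial image in $\bT$. Its orbits on $X_1$ thus lie in fibers of $X\to Y$, so $H_1\subset H$.

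Apply Corollary~\ref{cor:ML} in $G\times\bT$ and project to $G/H_1$. By the minimality of $H$, we get $H_1=H$. Thus $X_1$ is the preimage of a closed subset of $Y$. Since $(y_i)$ is generic, $X_1=X$.

It follows that $\varphi(X)$ is a dense subset of $\ol U$, and that $\ol U$ is $H$-stable. The open immersion $\varphi^{-1}(U)\to X$ is affine. By purity, its complement is the support of a reduced effective divisor $D$. The sequence $(x_i)$ is integral in $X\setminus D$, which is closed in $U\times Y$.

\emph{The stabilizer scheme $N\subset H$ of $D$ is infinitesimal.} Let $O$ be the largest open subset of $\ol U$ contained in $\varphi(X)$. It is dense and $H$-stable. A point $g\in N(\Omega)$ preserves $O\setminus U$, so it permutes the components of $\ol U\setminus U$ that meet $O$. By purity, the other components of $\ol U\setminus U$ are components of $\ol U\setminus O$. These are $H$-stable, because $H$ is connected. Hence $g$ stabilizes $U$, and $g=0$.

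Now replace $G$, $E$, $H$ and $X$ by their quotients by $N$. Replace $T$ by $T/(T\cap N)$ and $A$ by $H/(N+T)$. The divisor $D$ descends along the $N$-torsor $X\to X/N$ to an effective divisor whose stabilizer scheme in $H/N$ is trivial. The quotient maps are bijective, so the images of $U$ and of the two sequences have the required properties.
\end{proof}

\section{Descent along the Verschiebung}\label{sec:descent}

\subsection{Two descent lemmas}
Let $K\subset\Omega$ be a finitely generated field, let $Q$ be a power of $p$, and put $K'=K^Q$. For a semiabelian variety $E/K$, let $E'/K'$ be obtained from $E$ by transport along the isomorphism $K\to K'$, $x\mapsto x^Q$. Then $E'_K$ is the Frobenius twist $E^{(Q)}$. The relative Frobenius $E\to E'_K$ maps $E(K)$ into $E'(K')$.

The iterated Verschiebung $V:E'_K\to E$ is an isogeny whose composite with the relative Frobenius is $[Q]$. It is functorial in $E$ and compatible with base change \cite[VII$_{\mathrm A}$, \S4]{SGA3}. In particular, $V$ is defined over $K'$ if $E$ comes from a finite subfield of $K$. We put
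\[
\nu=2V:E'_K\longrightarrow E .
\]
The factor $2$ allows us to treat all characteristics at once.

\begin{lemma}\label{lem:bundle}
Let $\cL$ be a line bundle on an abelian variety $A/K$. Then $\nu^*\cL$ is the base change of a line bundle on $A'$.
\end{lemma}
\begin{proof}
We have $[2]^*\cL\cong\cS^{\otimes2}\otimes\cM$, where
\[
\cS=\cL\otimes[-1]^*\cL,\qquad \cM=\cL\otimes[-1]^*\cL^{-1}\in A^\vee(K).
\]
The bundle $V^*\cS$ is the pullback of the Poincar\'e bundle along $(1,\phi_{V^*\cL}):A'_K\to A'_K\times(A'_K)^\vee$. Homomorphisms of abelian varieties descend along purely inseparable field extensions, by Chow's theorem. So $V^*\cS$ descends to $K'$.

The dual of $V$ is the relative Frobenius of $A^\vee$. So $V^*\cM$ is the Frobenius twist of $\cM$, which also descends to $K'$.
\end{proof}

The next lemma is where integrality with respect to the divisor is used.

\begin{lemma}\label{lem:unit}
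Let $W$ be a geometrically integral quasi-projective $K'$-scheme, $\cM$ a line bundle on $W$, and $s$ a section of $\cM_K$. Suppose that a generic sequence $(w_i)$ in $W(K')$ is integral in the open set $\{s\neq0\}$. Then $u^{-1}s$ is defined over $K'$ for some $u\in K^\times$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:integral}(2) to $W$ over $K'$ and to $\{s\neq0\}$ over $K$, and then localize. We obtain a finitely generated unique factorization domain $R$ with fraction field $K$, and a model of $(W,\cM)$ over $R'=R^Q$, with the following properties. The section $s$ extends over $R$, each $w_i$ extends to an $R'$-point, and $w_i^*s$ vanishes nowhere on $\Spec R$.

As $R'\cong R$ is a unique factorization domain, the $R'$-module $w_i^*\cM$ has a generator $\epsilon_i$. Then $w_i^*s=u_i\epsilon_i$ with $u_i\in R^\times$. The group $R^\times/(R^\times)^Q$ is finite. So along a subsequence, all $u_i$ lie in $uK'$ for one $u\in K^\times$.

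Choose a basis $b_1=u,b_2,\dots,b_d$ of $K$ over $K'$, and write $s=\sum b_ls_l$ with $s_l\in H^0(W,\cM)$. For $l>1$, the section $s_l$ vanishes along the subsequence. Hence it is zero.
\end{proof}

\subsection{The equation of the boundary}\label{sub:equation}
We return to Setup~\ref{setup}. Let $\alpha:\ol Y\to J$ be an Albanese map, defined over $\bF$. Replacing $G_0$ by $G_0\times J$, $\beta$ by $(\beta,\alpha)$ and $E$ by $E\times J$ does not change $X$, $Z$ or $H$. So we may assume that $\alpha|_Y$ is the composite of $\beta$ with a homomorphism $G_0\to J$ defined over $\bF$.

The maps $\Pic(A\times\ol Y)\to\Pic(Z)\to\Pic(X)$ are surjective, because these varieties are smooth and $X\to Z$ is a torsor under a split torus. A line bundle on $A\times\ol Y$ is a product of pullbacks from the two factors and of a divisorial correspondence. The correspondence comes from $A\times J$. A line bundle on $\ol Y$ is the product of a constant one and one from $\Pic^0(J)$. Therefore
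\begin{equation}\label{eq:class}
\cO(D)\cong\pr^*\cN,\qquad \cN=\cN_0\otimes(1\times\alpha)^*\cL,
\end{equation}
where $\cN_0$ is pulled back from a constant line bundle on $Y$, and $\cL$ is a line bundle on $A\times J$.

Let $s$ be a section of $\pr^*\cN$ with divisor $D$. Write $s=s_0+\dots+s_m$, where the $s_j$ are nonzero eigensections of $T$ with distinct characters $\chi_j$. The divisor of $s_j$ is $\pr^*D_j$ for an effective divisor $D_j$ on $Z$. With $f_j=s_j/s_0$, we have
\begin{equation}\label{eq:D}
D=\pr^*D_0+\dv(1+f_1+\dots+f_m).
\end{equation}
The common kernel of the characters $\chi_j\chi_0^{-1}$, as a subgroup scheme of $T$, stabilizes $D$. So it is trivial, and these characters generate the character group of $T$.

Call a finitely generated field $K\subset\Omega$ \emph{large} if all these objects and all the $x_i$ are defined over $K$, the torus $T$ is split over $K$, and the constant objects come from a finite subfield of $K$. Large fields exist because $(x_i)$ is integral.

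\subsection{Descent of the boundary}

\begin{proposition}\label{prop:descent}
Let $K$ be large and let $Q$ be a power of $p$.
\begin{enumerate}
\item The abelian variety $A/K$ is the base change of an abelian variety over $K^Q$.
\item For all large $i$, we have $f_j(x_i)\in K^Q$ for every $j$.
\item Suppose that $A$ comes from a finite subfield of $K$. Then for all large $i$, the divisors $t_{a_i}^*D_j$ on $A\times Y$ are defined over $K^Q$.
\end{enumerate}
\end{proposition}
\begin{proof}
For (2) and (3), it is enough to show that every subsequence has a further subsequence along which they hold. So we may pass to subsequences freely.

\emph{Step 1: a cover defined over $K'=K^Q$.} The $e_i$ generate a finitely generated group $\Gamma\subset E(K)$. We may assume that they are all congruent modulo $2Q\Gamma$, and that all $y_i$ lie in $Y(K')$. Let $b$ be one of the $e_i$, and let $(a,g)\in A\times G_0$ be its image. Then $g\in\beta(Y(K'))\subset G_0(K')$. We can write
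\[
e_i=b+\nu(z_i),\qquad z_i\in E'(K'),
\]
with $z_i$ in the image of $\Gamma$ under the relative Frobenius. Let $w_i\in G_0'(K')$ be the image of $z_i$.

The scheme
\[
\{(w,y)\in G_0'\times Y:\ g+\nu(w)=\beta(y)\}
\]
is defined over $K'$, is finite over $Y$, and contains the $K'$-points $(w_i,y_i)$. We may assume that these points are generic in a geometrically integral closed $K'$-subscheme $\wt Y$. Since $(y_i)$ is generic, $\wt Y\to Y$ is finite and surjective. Put
\[
\wt X=E'\times_{G_0'}\wt Y,\qquad \wt Z=A'\times\wt Y .
\]
These are geometrically integral $K'$-schemes. The first is an $H'$-torsor over $\wt Y$ and a $T'$-torsor over $\wt Z$. We have compatible finite surjective maps
\begin{align*}
\pi&:\wt X_K\to X,& (z,w,y)&\mapsto(b+\nu(z),y),\\
\ol\pi&:\wt Z_K\to Z,& (z,w,y)&\mapsto(a+\nu(z),y).
\end{align*}
The map $\pi$ is equivariant for $\nu:H'_K\to H$.

The points $\wt x_i=(z_i,w_i,y_i)\in\wt X(K')$ lift the $x_i$, so they form a generic sequence. They are integral in $\wt X$, which is closed in $E'\times Y$. Hence they are integral in $\pi^{-1}(X\setminus D)$.

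\emph{Step 2: the equation descends.} The composite $(1\times\alpha)\circ\ol\pi$ is a $K'$-morphism $\wt Z\to(A\times J)'$, followed by $\nu$ and then by translation by the image of $b$. Apply Lemma~\ref{lem:bundle} to the corresponding translate of $\cL$. By \eqref{eq:class}, we find that $\ol\pi^*\cN$ is the base change of a line bundle on $\wt Z$. We use this bundle to give $\pi^*\pr^*\cN$ a $K'$-structure.

By Lemma~\ref{lem:unit}, there is $u\in K^\times$ such that $u^{-1}\pi^*s$ is defined over $K'$. The sections $u^{-1}\pi^*s_j$ are eigensections of $T'_K$ with the distinct characters $\chi_j\circ\nu$. The decomposition into eigenspaces is defined over $K'$, so each of them is defined over $K'$.

Thus the functions $f_j\circ\pi$ and the divisors $\pi^*D$ and $\ol\pi^*D_j$ are all defined over $K'$. Evaluating $f_j\circ\pi$ at $\wt x_i$ proves (2).

\emph{Step 3: the stabilizer.} Let $\wt N\subset H'$ be the stabilizer scheme of the $K'$-divisor $\pi^*D$. We claim that $\wt N_K$ is the kernel of $\nu:H'_K\to H$. It clearly contains this kernel.

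Conversely, let $\Lambda$ be a $K$-algebra and $z\in\wt N(\Lambda)$. Then $D_\Lambda$ and its translate by $\nu(z)$ have the same pullback under $\pi$. As $Y$ is smooth and $\wt Y$ is integral, $\wt Y\to Y$ is flat outside a closed subset of $Y$ of codimension at least two. Also $\wt X_K\to X\times_Y\wt Y_K$ is a torsor under $\ker\nu$. So $\pi$ is faithfully flat over an $H$-stable open set $X^\flat\subset X$ whose complement has codimension at least two. The two divisors therefore agree on $X^\flat_\Lambda$.

Now $D$ is the schematic closure of $D\cap X^\flat$, and this persists under the flat base change $K\to\Lambda$. So $\nu(z)$ stabilizes $D_\Lambda$. By Setup~\ref{setup}(1), $\nu(z)=0$, which proves the claim.

It follows that $H\cong(H'/\wt N)_K$. Dividing by the image of $T'$ proves (1).

\emph{Step 4: the divisors $D_j$.} Under the hypothesis of (3), we have $\ol\pi=t_a\circ\theta$, where $\theta:\wt Z\to Z$ is finite, surjective and defined over $K'$. Let $Z^\flat$ be the open set over which $\theta$ is flat. It is defined over $K'$, and its complement has codimension at least two.

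The divisor $t_a^*D_j$ is the schematic image in $Z$ of the restriction of $\ol\pi^*D_j$ to $\theta^{-1}(Z^\flat)$. Schematic images commute with field extension, so $t_a^*D_j$ is defined over $K'$. Finally $a_i-a\in\nu(A'(K'))\subset A(K')$, and (3) follows.
\end{proof}

\section{The isotriviality theorem}\label{sec:iso}

\begin{theorem}\label{thm:iso}
In Setup~\ref{setup}, some dense open subset $W\subset X\setminus D$ can be identified with a constant open subset of a constant smooth projective variety, in such a way that the $x_i$ lying in $W$ form an $F$-divisible sequence.
\end{theorem}

We keep the notation of \S\ref{sub:equation}. We treat first the abelian coordinates and then the toric ones.

\subsection{The abelian coordinates}

\begin{lemma}\label{lem:Aconstant}
The abelian variety $A$ has a model over $\bF$.
\end{lemma}
\begin{proof}
Fix a prime $\ell\geq3$ different from $p$. Choose a large field $K$ over which $A$ has a polarization and a full level $\ell$ structure. These define a $K$-point of a fine moduli scheme over $\bF_p$ \cite[Theorem 7.9]{GIT}.

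By Proposition~\ref{prop:descent}(1), $A$ descends to $K^Q$. The polarization and the level structure descend with it, since $K/K^Q$ is purely inseparable. So the moduli point is defined over $K^Q$ for every $Q$, and hence over a finite subfield of $K$.
\end{proof}

We fix this constant structure on $A$. Proposition~\ref{prop:descent}(3) then applies to the field $K$ just chosen and to all its finitely generated extensions. Let $\phi:A\to A^\vee$ be the homomorphism attached to $\cL|_{A\times0}$. It is defined over $\bF$ by Lemma~\ref{lem:constant}.

The line bundles on $A$ attached to the $T$-torsor $H\to A$ are algebraically trivial. So for every $j$ and every $y\in Y$, the restriction of $\cO(D_j)$ to $A\times\{y\}$ has associated homomorphism $\phi$.

\begin{lemma}\label{lem:nondeg}
The homomorphism $\phi$ is an isogeny.
\end{lemma}
\begin{proof}
Let $A_1$ be the reduced identity component of $\ker\phi$. On a general $A_1$-orbit in $Z$, the divisor $D_j$ restricts to an effective, algebraically trivial divisor, hence to zero. So each $D_j$ is $A_1$-stable.

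Let $H_1\subset H$ be the preimage of $A_1$. The function $(g,x)\mapsto f_j(g+x)/f_j(x)$ is a unit on $H_1\times X$, and it equals $1$ when $g=0$. By Rosenlicht's lemma, a unit on a product of irreducible varieties is a product of units on the factors, and a unit on a connected algebraic group that equals $1$ at the origin is a character. So this function is a character $\theta_j(g)$ of $H_1$.

By \eqref{eq:D}, the common kernel of the $\theta_j$ stabilizes $D$, so it is trivial. Therefore $H_1$ is a torus, and $A_1=0$.
\end{proof}

\begin{lemma}\label{lem:abelian}
After translating $D$ and the $x_i$ by one element of $H$, the sequence $(a_i)$ is $F$-divisible and the divisors $D_j$ are constant.
\end{lemma}
\begin{proof}
Choose $y\in Y(\bF)$ with $A\times\{y\}\not\subset D_0$, and let $\Delta$ be the restriction of $D_0$ to this fiber. Let $\cL_0$ be a constant line bundle on $A$ algebraically equivalent to $\cO(\Delta)$. By Lemma~\ref{lem:nondeg}, $\cO(\Delta)\cong t_{a_*}^*\cL_0$ for some $a_*\in A$. Enlarge $K$ so that $y$, $\cL_0$ and $a_*$ are defined over it.

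The point $\phi(a_i+a_*)\in A^\vee$ is the class of $t_{a_i}^*\cO(\Delta)\otimes\cL_0^{-1}$. By Proposition~\ref{prop:descent}(3), for each $Q$ it lies in $A^\vee(K^Q)$ when $i$ is large. By Lemma~\ref{lem:div}(3), the sequence $(a_i+a_*)$ is $F$-divisible.

Translating by a lift of $a_*$ to $H$, we may assume that $(a_i)$ itself is $F$-divisible. Proposition~\ref{prop:descent}(3) then shows that $D_j=t_{-a_i}^*(t_{a_i}^*D_j)$ is defined over $K^Q$ for every $Q$. So $D_j$ is constant.
\end{proof}

\subsection{The toric coordinates}

\begin{proof}[Proof of Theorem~\ref{thm:iso}]
The statement is unchanged by the translation in Lemma~\ref{lem:abelian}, so we make that translation. Let $Z^\circ$ be the constant open set $Z\setminus\bigcup_jD_j$, and put $X^\circ=\pr^{-1}(Z^\circ)$. The $f_j$ are units on $X^\circ$, and $x_i\in X^\circ$ for large $i$.

Since the $\chi_j\chi_0^{-1}$ generate the character group of $T$, there are Laurent monomials $g_1,\dots,g_d$ in the $f_j$ whose characters form a basis of that group. They give an isomorphism
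\[
(g_1,\dots,g_d,\pr):X^\circ\xrightarrow{\ \sim\ }\bG_m^d\times Z^\circ ,
\]
which we use to make $X^\circ$ constant. By Setup~\ref{setup}(2), Lemma~\ref{lem:abelian} and Proposition~\ref{prop:descent}(2), the sequence $(x_i)$ is $F$-divisible.

For each $j$, the sequence $(x_i,f_j(x_i))$ is $F$-divisible and generic in the graph of $f_j$. By Lemma~\ref{lem:div}(2), $f_j$ is defined over $\bF$. By \eqref{eq:D}, the set $W=X^\circ\setminus D$ is therefore a constant open subset of $(\bP^1)^d\times A\times\ol Y$.
\end{proof}

\section{Proof of Theorem~\ref{thm:tech}}\label{sec:final}

It remains to carry the constant structure from $W$ to $G$. The following lemma is part of Serre's theory of the generalized Albanese variety \cite{Se59}. We include the short proof.

\begin{lemma}\label{lem:albanese}
Let $W$ be a constant dense open subset of a constant smooth irreducible projective variety $\ol W$, and let $\varphi:W\to G$ be a morphism to a semiabelian variety. Then $\varphi=c+\psi\circ\lambda$, where $\lambda:W\to G_1$ is a morphism defined over $\bF$ to a constant semiabelian variety, $\psi:G_1\to G$ is a homomorphism, and $c\in G$.
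\end{lemma}
\begin{proof}
Let $J_1$ be the Albanese variety of $\ol W$. After a translation, the map from $W$ to the maximal abelian quotient of $G$ factors through a homomorphism from $J_1$. Pull $G$ back along this homomorphism. We get an extension $G_1$ of $J_1$ by $\bG_m^n$, classified by $\cM_1,\dots,\cM_n\in J_1^\vee$, together with a lift $\lambda:W\to G_1$ of $\varphi$.

The lift consists of rational sections of the bundles $\cM_l|_{\ol W}$ whose divisors are supported on $\ol W\setminus W$. Such divisors are constant. Since $J_1^\vee=\Pic^0(\ol W)_{\mathrm{red}}$, the $\cM_l$ are constant, and hence so is $G_1$. A rational section with constant divisor is a scalar multiple of one defined over $\bF$. So a translate of $\lambda$ by a point of $\bG_m^n$ is defined over $\bF$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tech}]
By purity, $\ol U\setminus U$ is empty or of pure codimension one in $\ol U$. This remains true after translating $U$ and dividing $G$ by an infinitesimal subgroup scheme, because the quotient map is a bijective isogeny. For the same reason, it suffices to prove the conclusions of the theorem after these operations.

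By Proposition~\ref{prop:torsor} and Theorem~\ref{thm:iso}, we may therefore assume, along a subsequence, that $P_i=\varphi(x_i)$. Here $\varphi:W\to U$ is a morphism, $W$ is as in Lemma~\ref{lem:albanese}, and $(x_i)$ is an $F$-divisible sequence in $W$.

Write $\varphi=c+\psi\circ\lambda$ as in that lemma, and put $G'=\psi(G_1)$. Since $(P_i)$ is generic, $\ol U\subset c+G'$. By Lemma~\ref{lem:constant}, there is a bijective isogeny $h:G'\to G_0$ to a constant semiabelian variety, and $h\psi$ is defined over $\bF$. So the sequence $h(P_i-c)=h\psi\lambda(x_i)$ is $F$-divisible. This proves (2).

By Lemma~\ref{lem:div}(2), the closed subvariety $X_0=h(\ol U-c)$ is constant. Its open subset $h(U-c)$ contains $h\psi\lambda(W)$, which is dense, constructible and defined over $\bF$. So the boundary $X_0\setminus h(U-c)$ lies in a constant proper closed subset of $X_0$. Being empty or of pure codimension one, the boundary is a union of irreducible components of that subset. It is therefore constant, which proves (1).
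\end{proof}

\end{document}
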